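\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs,yhmath}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spd}{Spd}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Dm}{\mathrm{D}_{\mathrm{mot}}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\iHom}{\underline{\mathrm{RHom}}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\Bun}{\mathrm{Bun}_{\bG}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cF}{\mathcal{F}}
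\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[A Finiteness Theorem for Newton strata]{A Finiteness Theorem for the coherent cohomology of Newton strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the flag variety attached to a reductive group $\bG$ over $\Qp$ and a minuscule cocharacter. We prove that the compactly supported cohomology of every Newton stratum $X^b$, basic or not, with coefficients in a homogeneous vector bundle and an admissible smooth representation of $\bG_b(\Qp)$, is an admissible locally analytic representation of $\bG(\Qp)$. This is a $p$-adic counterpart of the admissibility theorem of Kashiwara--Schmid for real orbits.

The proof rests on an equivariant Proper Mapping Theorem for analytic $\mathcal{D}$-modules on flag varieties. It applies to pullbacks of admissible sheaves on $\Bun$, and also to direct images along Hodge--Tate period maps.
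\end{abstract}
\maketitle

\section{Introduction}
Let $\bG$ be a connected reductive group over $\Qp$, put $G=\bG(\Qp)$, and let $K$ be a finite extension of $\Qp$ which splits $\bG$. Let $X$ be the analytification of a partial flag variety of $\bG_K$, and let $\mathfrak{g}$ be the Lie algebra of $\bG_K$. Bode's noncommutative version of Kiehl's Proper Mapping Theorem has the following consequence.

\begin{theorem}[{see \cite[Corollary 1.4]{Bode}}]\label{bode}
If $\cM$ is a coadmissible twisted $\wideparen{\mathcal{D}}$-module on $X$, then every $\HH^j(X,\cM)$ is a coadmissible $\wideparen{U(\mathfrak{g})}$-module.
\end{theorem}

Results of this kind are meant to produce admissible locally analytic representations of $G$, in the sense of Schneider--Teitelbaum \cite{ST}, from the geometry of $X$. Ardakov's equivariant localization theorem \cite{Ard} provides a framework for this. In practice, however, it is hard to decide whether a given equivariant module is coadmissible. The purpose of this paper is to prove admissibility for the equivariant sheaves which $p$-adic Hodge theory puts on $X$.

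Suppose that $X$ is the flag variety of a minuscule cocharacter $\mu$. A point of $X$ determines a modification of the trivial $\bG$-bundle on the Fargues--Fontaine curve. Sorting the points by the isomorphism class $b\in B(\bG)$ of the modified bundle gives the \emph{Newton stratification}
\[
X=\bigsqcup_b X^b
\]
of Caraiani--Scholze \cite{CS}. There are finitely many nonempty strata, and they are locally closed and $G$-stable. After a finite extension of $K$, the stratum $X^b$ carries a $G$-equivariant torsor under the $\sigma$-centralizer $G_b=\bG_b(\Qp)$. A smooth representation $\pi$ of $G_b$ over $K$ thus defines an \'etale sheaf $\cF_\pi$ on $X^b$, which we extend by zero to $X$. For a vector bundle $\cV$ on $X$ we put
\[
\HH^j_c(X^b,\pi\otimes\cV):=\HH^j(X_{\text{\'et}},\cF_\pi\otimes_K\cV).
\]
These groups carry a natural solid structure, see section 3.

\begin{theorem}\label{main}
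Let $X^b$ be any Newton stratum, $\pi$ an admissible smooth representation of $G_b$ over $K$, and $\cV$ a $\bG_K$-equivariant vector bundle on $X$. Then $\HH^j_c(X^b,\pi\otimes\cV)$ is an admissible locally analytic representation of $G$ for every $j$.
\end{theorem}

Part of the assertion is that these spaces are Hausdorff. Serre duality then gives a statement about ordinary coherent cohomology.

\begin{corollary}\label{opencor}
Let $U\subseteq X$ be an open union of Newton strata and $\cV$ a $\bG_K$-equivariant vector bundle. Then $\HH^j(U,\cV)$ is a coadmissible module over the distribution algebra $D(G,K)$ for every $j$.
\end{corollary}

Some comments may help to place these results.
\begin{enumerate}[(i)]
\item For a real reductive group, Kashiwara--Schmid \cite{KS} showed that an equivariant constructible complex on the flag variety, tensored with a homogeneous bundle, has admissible cohomology. In Theorem \ref{main} the Newton strata replace the real orbits, and representations of $G_b$ replace equivariant local systems.
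\item For Drinfeld's space, Corollary \ref{opencor} is due to Schneider--Teitelbaum \cite{STb} for top forms and to Orlik \cite{Or} in general. For its coverings in dimension one there are the results of Dospinescu--Le Bras \cite{DLB}, Patel--Schmidt--Strauch \cite{PSS} and Ardakov--Wadsley \cite{AW}; see also \cite{LSW1, LSW2} for recent related work. Parabolically induced situations are the subject of Orlik--Strauch \cite{OS}.
\item A general stratum is not a rigid analytic variety, and it cannot be recognized from its classical points. Unless $(\bG,\mu)$ is fully Hodge--Newton decomposable, the non-basic strata meet the semistable locus in a nonempty set without any classical point \cite{CFS}. The explicit descriptions by translates of Schubert varieties used in \cite{STb, Or} are then unavailable. Our proof needs no description of the strata and treats them all alike.
\item Instead of coadmissibility we work with \emph{suave} objects, the abstract form of universal local acyclicity. The central step, Theorem \ref{criterion}, is a Cartan--Serre argument which shows that a suave complex of locally analytic representations has admissible cohomology. The corresponding principle for smooth representations is due to Fargues--Scholze \cite{FS} and Heyer--Mann \cite{HM}, and Hansen--Mann \cite{HaM} used six functors in a similar spirit to study mod $p$ admissibility. The formulation of localization by stacks in subsection 4.2 follows Rodr\'iguez Camargo \cite{RC} and, for real groups, Scholze \cite{SchR}.
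\item We use several recent foundational results, some of them so far available only as preprints. They concern solid representations \cite{RR1, RR2}, analytic de Rham stacks \cite{RC, ABLRS}, motives on $\Bun$ \cite{SchB, SchM} and their realization \cite{Aoki}. What we need from them is stated in sections 2 and 5.
\end{enumerate}

The same method gives a Proper Mapping Theorem for period maps, which are morphisms of diamonds rather than of rigid varieties. The direct image below is defined in section 6.

\begin{corollary}\label{periodcor}
Let $S$ be a smooth proper rigid $K$-variety, $\widetilde S\to S$ a pro-\'etale torsor under a compact open subgroup $G_0\leq G$, and $f:\widetilde S\to X$ a $G_0$-equivariant morphism to a partial flag variety. Let $\cM$ be a vector bundle with integrable connection on $S$ and $\cV$ a $\bG_K$-equivariant vector bundle on $X$. Then every $\HH^j(X,f^{\dR}_*\cM\otimes\cV)$ is an admissible locally analytic representation of $G_0$.
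\end{corollary}

Section 2 contains a version of Schwartz' Theorem for solid modules and collects the results we quote. In section 3 we define the cohomology groups and state the main result in its general form, Theorem \ref{general}. Its proof occupies sections 4 and 5: the first treats global sections of suave analytic $\mathcal{D}$-modules, and the second produces such modules from $\Bun$. Section 6 derives the corollaries, shows that every stratum contributes nonzero representations, and gives examples.

\subsection*{Notation}
Throughout, $K$ is a finite extension of $\Qp$ with valuation ring $R$. Condensed sets are light and Banach spaces are of countable type. We write $\D(A)$ for the derived $\infty$-category of solid left modules over a solid $K$-algebra $A$. Tensor products of solid modules are derived, and taken over $K$ if no ring is shown. The enriched Hom of $\D(A)$ is $\iHom_A(-,-)\in\D(K)$, and $[-,-]=\iHom_K(-,-)$.

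Rigid varieties are partially proper and are viewed as Berkovich spaces. The words `open' and `\'etale' are meant in the sense of \cite{Ber}.

\section{Background}
\subsection{Schwartz' Theorem for solid modules}
Put $\mathsf S^\circ=\prod_{\mathbb N}R$ and $\mathsf S=\mathsf S^\circ[1/p]$. We use the following standard facts, see \cite[section 3]{RR1} and, for the last one, \cite[section 2.12]{Mann}.
\begin{enumerate}[(i)]
\item $\mathsf S$ is a flat, compact, projective generator of the category of solid $K$-vector spaces. Every compact object of $\D(K)$ is a finite direct sum of shifts of retracts of $\mathsf S$.
\item Banach spaces embed fully faithfully in solid spaces, and strict exact sequences remain exact. For a Banach space $B$, the complex $[\mathsf S,B]$ is the Banach space $c_0(B)$ of null sequences, in degree zero.
\item The solid tensor product of two connective $p$-complete complexes of $R$-modules is $p$-complete.
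\end{enumerate}

Let $A$ be a Banach $K$-algebra, not necessarily commutative, with unit ball $A^\circ$. For $N\in\D(A)$ write $N^*=\iHom_A(N,A)$. The module $P=A\otimes\mathsf S$ is a compact projective generator, with $P^*=c_0(A)$ and $P^*\otimes_AP=c_0(A)\otimes\mathsf S$. An endomorphism of $P$ is of \textbf{trace class} if it comes from an element of $P^*\otimes_AP$.

The next lemma plays the role which Schwartz' Theorem has in \cite[section 2]{Bode}.

\begin{lemma}\label{schwartz}
If $u\in\End_A(P)$ is of trace class, then the cokernel of $1-u$ is a quotient of $A^r$ for some $r$.
\end{lemma}
\begin{proof}
Let $u$ come from $t$, and choose $k$ such that $p^kt$ comes from $c_0(A^\circ)\otimes_R\mathsf S^\circ$. The reduction of $c_0(A^\circ)$ modulo $p^{k+1}$ is the direct sum $\bigoplus_{\mathbb N}A^\circ/p^{k+1}$. Hence $p^kt$ has only finitely many nonzero components modulo $p^{k+1}$. So $t=t_0+pt_1$, where $t_0$ is an element of $A^r\otimes\mathsf S$ for some $r$ and $t_1$ is an element of $c_0(A^\circ)\otimes_R\mathsf S^\circ$.

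Accordingly $u=\alpha\gamma+pu_1$, with $\gamma:P\to A^r$ and $\alpha:A^r\to P$, and with $u_1$ induced by an endomorphism of $A^\circ\otimes_R\mathsf S^\circ$. This module is $p$-complete, so $1-pu_1$ is invertible. The maps $1-pu_1$ and $\alpha\gamma$ agree after projection to the cokernel of $1-u$. Therefore $\alpha$ maps $A^r$ onto this cokernel.
\end{proof}

\begin{definition}
An object $N\in\D(A)$ is \textbf{dualizable} if the natural map $N^*\otimes_AW\to\iHom_A(N,W)$ is an isomorphism for every $W\in\D(A)$.
\end{definition}

For commutative Huber rings, the following is a theorem of Andreychev \cite{And}.

\begin{proposition}\label{perfect}
A dualizable object of $\D(A)$ is perfect, that is, it is a retract of a finite complex of finite free $A$-modules.
\end{proposition}
\begin{proof}
Let $N$ be dualizable. Since $K$ is compact in $\D(K)$, the object $N$ is compact in $\D(A)$. It is thus a retract of a finite complex of copies of $P$, and after a shift we may assume $N\in\D^{\leq0}(A)$. The module $\HH^0(N)$ is the filtered union of its submodules which are quotients of $P$. By compactness, the map $N\to\HH^0(N)$ factors through one of them. So there is a map $e:P\to N$ which is surjective on $\HH^0$.

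The identity of $N$ comes from $\HH^0(N^*\otimes_AN)$, so $e$ comes from $\HH^0(P^*\otimes_AN)$. The cone of $e$ lies in $\D^{\leq-1}(A)$ and $P^*$ lies in degree zero. Hence this element lifts to $P^*\otimes_AP$. We obtain a trace class endomorphism $u$ with $eu=e$. Thus $\HH^0(N)$ is a quotient of the cokernel of $1-u$, and Lemma \ref{schwartz} gives a map $A^r\to N$ which is surjective on $\HH^0$.

The cone of this map is dualizable and lies in $\D^{\leq-1}(A)$. Repeating the argument gives, for each $k$, a finite complex $Q_k$ of finite free modules and a map $Q_k\to N$ with cone in $\D^{\leq-k}(A)$. For large $k$, every map from $N$ to an object of $\D^{\leq-k}(A)$ vanishes. So $N$ is a retract of $Q_k$.
\end{proof}

Perfect objects of $\D(A)$ are the same as perfect complexes over the underlying ring. If $A$ is Noetherian, their differentials are strict. Their solid cohomology groups are then finitely generated $A$-modules with the canonical Banach topology.

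\subsection{Suave objects}
Consider a six-functor formalism and a map $s:Y\to T$ for which $s_!$ is defined. An object $\cM\in\D(Y)$ is \textbf{suave} over $T$ if it is a left adjoint in the $2$-category of kernels \cite[Definition 4.4.1]{HM}. Explicitly, there must be an object $\mathbb D\cM$ and maps
\begin{equation}\label{adjunction}
\Delta_!\one\to\cM\boxtimes\mathbb D\cM,\qquad s_!(\cM\otimes\mathbb D\cM)\to\one
\end{equation}
satisfying the two triangle identities. In that case $\mathbb D\cM=\sHom(\cM,s^!\one)$. The map $s$ is \textbf{cohomologically smooth} if $\one$ is suave and $s^!\one$ is invertible. For a \textbf{cohomologically proper} map one has $s_!=s_*$, compatibly with base change and the projection formula.

\begin{lemma}[{see \cite[sections 4.4--4.6]{HM}}]\label{suave}
Let all objects and maps be over $T$.
\begin{enumerate}[(i)]
\item If $\cM$ is suave, so is $\mathbb D\cM$. Moreover $\mathbb D\mathbb D\cM\cong\cM$, and $\mathbb D\cM\otimes s^*W\cong\sHom(\cM,s^!W)$ for all $W\in\D(T)$.
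\item Suave objects are stable under cones and under tensoring with dualizable objects. Suaveness is preserved by base change in $T$ and can be checked on a cover of $T$.
\item Pullback along cohomologically smooth maps and pushforward along cohomologically proper maps preserve suave objects.
\item Cohomological smoothness and properness are stable under composition and base change, and can be checked on a cover of the target. Cohomological smoothness can also be checked on a cohomologically smooth cover of the source.
\end{enumerate}
\end{lemma}

When no base is mentioned, `suave' means suave over $K$.

\subsection{Analytic de Rham stacks and motives}
We use the Gelfand stacks of \cite{ABLRS}, with their six-functor formalism $\D(-)$ of solid quasi-coherent sheaves. All Gelfand stacks are over $K$ and quasi-finite dimensional (qfd). A smooth rigid variety $Y$ of dimension $d$ is a Gelfand stack. It is cohomologically smooth over $K$ with dualizing object $\Omega^d_Y[d]$, and it is cohomologically proper over $K$ if it is proper.

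\begin{theorem}[{see \cite[sections 1.2, 1.3, 4 and 5]{ABLRS}}]\label{derham}
There is a functor $Y\mapsto Y^{\dR}$ from qfd arc-stacks over $K$ to Gelfand stacks, commuting with limits and colimits, with the following properties.
\begin{enumerate}[(i)]
\item For a smooth rigid variety $Y$, the map $q_Y:Y\to Y^{\dR}$ is the quotient by the overconvergent neighbourhood of the diagonal. If $Y'\to Y$ is \'etale, then $Y'=Y\times_{Y^{\dR}}Y'^{\dR}$.
\item If $Z\subseteq Y$ is a closed subset with complement $j:U\to Y$, then $Y\times_{Y^{\dR}}Z^{\dR}$ is the overconvergent neighbourhood of $Z$, and $\D(Z^{\dR})$ is the quotient of $\D(Y^{\dR})$ by $j_!\D(U^{\dR})$.
\item If $f$ is smooth, then $f^{\dR}$ is cohomologically smooth. If $f$ is proper and, locally on the target, locally of quasi-finite dimension, then $f^{\dR}$ is cohomologically proper.
\item For a compact $p$-adic Lie group $G_0$, the stack $\underline{G_0}^{\dR}$ is the spectrum $G_0^{\sm}$ of the ring of locally constant functions on $G_0$.
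\end{enumerate}
\end{theorem}

Objects of $\D(Y^{\dR})$ are called \textbf{analytic $\mathcal D$-modules}. For a smooth rigid variety $Y$, the vector bundles on $Y^{\dR}$ are the vector bundles on $Y$ with integrable connection.

We write $\Dm(-)$ for Scholze's six-functor formalism of Berkovich motives on arc-stacks \cite{SchB}, with coefficients in $K$ regarded as a discrete field. It satisfies excision as in (ii), and smooth maps are cohomologically smooth. An \'etale sheaf of $K$-vector spaces defines a motive, compatibly with colimits, pullback, extension by zero and $e_!$ for \'etale $e$. In both formalisms, the classifying stack of a pro-$p$ group is cohomologically proper over the point, because $p$ is invertible \cite[section 5.3]{HM}.

Aoki shows that a realization of Berkovich motives is determined by a smooth, homologically trivial ring stack with an absolute value, subject to the Kummer and Artin--Schreier conditions, whose open unit disc is homologically trivial. He applies this to the stacks of \cite{ABLRS}; compare \cite[Remark 2.1]{SchM}. For the ring stack $(\mathbb A^1)^{\dR}$, and after $K$-linear extension, the result reads as follows.

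\begin{theorem}[{see \cite[sections 1.2, 1.3]{Aoki}}]\label{aoki}
For rigid $K$-varieties $Y$ there are $K$-linear, symmetric monoidal, colimit-preserving functors
\[
\rho:\Dm(Y)\to\D(Y^{\dR})
\]
which form a morphism of six-functor formalisms. In particular they commute with $f^*$ and $f_!$, and with $f_*$ for proper $f$.
\end{theorem}

\subsection{Locally analytic representations}
Let $G_0$ be a uniform pro-$p$ group and let $\Lambda=R[[G_0]][1/p]$ be its solid Iwasawa algebra. By \cite[section 4]{ST} we have $D(G_0,K)=\varprojlim A_n$, where $A_n=D_{r_n}(G_0,K)$ for a sequence $r_n\in p^{\mathbb Q}\cap(1/p,1)$ increasing to $1$. The $A_n$ are Noetherian Banach algebras. The maps $A_{n+1}\to A_n$ are flat and compact, and $g\mapsto g^{-1}$ extends to an anti-automorphism $\iota$ of each $A_n$.

A \textbf{coadmissible} module is a limit $M=\varprojlim M_n$ of finitely generated $A_n$-modules with $A_n\otimes_{A_{n+1}}M_{n+1}\cong M_n$. An \textbf{admissible} representation is the strong dual of such a module. As the maps $M_{n+1}\to M_n$ are compact, the solid space attached to this dual is $\varinjlim M_n^\vee$, where $(-)^\vee$ denotes the underived solid dual \cite[section 3]{RR1}. We identify admissible representations with these solid spaces. For a general $p$-adic Lie group, admissibility is tested on any uniform open subgroup.

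We give $\D(\Lambda)$ the tensor product and internal Hom over $K$, with diagonal actions. Put $\RG(G_0,-)=\iHom_\Lambda(K,-)$, so that $\iHom_\Lambda(N,W)=\RG(G_0,[N,W])$. Let $G_0^{\la}$ be the spectrum of the ring of locally analytic functions on $G_0$.

\begin{theorem}[{see \cite{RR1}, \cite{RR2}, \cite[section 6]{RC}}]\label{solidla}
\leavevmode
\begin{enumerate}[(i)]
\item The trivial module $K$ is perfect over $\Lambda$.
\item The category $\D(BG_0^{\la})$ is a full symmetric monoidal subcategory of $\D(\Lambda)$, compatibly with the forgetful functors to $\D(K)$. The right adjoint of the inclusion is
\[
W\mapsto W^{\la}=\varinjlim_n\iHom_\Lambda(A_n,W).
\]
\item The stack $BG_0^{\la}$ is cohomologically smooth over $K$.
\end{enumerate}
\end{theorem}

The references write the colimit in (ii) with analytic distribution algebras. These form a pro-system isomorphic to $(A_n)_n$.

\section{Statement of the Theorem}
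\subsection{Cohomology with coefficients in a sheaf and a bundle}
Let $X$ be a partial flag variety of $\bG_K$, of dimension $d$, and let $\cV$ be a vector bundle on $X$. For $\cF\in\Dm(X)$ we put
\[
\RG(X,\cF\otimes\cV):=\RG\bigl(X,q_X^*\rho(\cF)\otimes_{\cO_X}\cV\bigr)\in\D(K).
\]
For \'etale sheaves this has a description which involves neither motives nor stacks.

\begin{lemma}\label{classical}
The functor $\cF\mapsto\RG(X,\cF\otimes\cV)$ commutes with colimits. For an \'etale map $e:Y\to X$ of rigid varieties, it sends $e_!K$ to the compactly supported coherent cohomology $\RG_c(Y,e^*\cV)$, functorially in $Y$. For an \'etale sheaf $\cF$, the underlying complex of vector spaces is $\RG(X_{\text{\rm \'et}},\cF\otimes_K\cV)$.
\end{lemma}
\begin{proof}
The first claim holds because $X$ is cohomologically proper over $K$. Theorem \ref{aoki}, Theorem \ref{derham}.(i) and base change give $q_X^*\rho(e_!K)=e_!\cO_Y$, and the projection formula gives the second claim.

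The space $X$ is compact and has finite cohomological dimension for \'etale sheaves of $K$-vector spaces. So $\cF\mapsto\RG(X_{\text{\'et}},\cF\otimes_K\cV)$ also commutes with colimits, and it has the same values on the sheaves $e_!K$, functorially in $Y$. Every \'etale sheaf has a resolution by direct sums of such sheaves, which proves the last claim.
\end{proof}

If $\cF$ and $\cV$ are equivariant for a subgroup of $G$, then the elements of this subgroup act on the solid spaces $\HH^j(X,\cF\otimes\cV)$ by functoriality.

\subsection{Newton strata}
Assume now that $X$ is the flag variety of a minuscule cocharacter $\mu$. The Bia\l ynicki-Birula map identifies $X$ with a Schubert cell in the $B_{\dR}^+$-affine Grassmannian \cite[section 3.4]{CS}. Modifying the trivial bundle therefore defines the Beauville--Laszlo map
\[
\beta:[X/\underline G]\to\Bun .
\]
For $b\in B(\bG)$ let $i_b:\Bun^b\to\Bun$ be the corresponding Harder--Narasimhan stratum, and let $X^b\subseteq X$ be its preimage. Over $\overline{\mathbb F}_p$, the stratum $\Bun^b$ is the classifying stack of the automorphism group of a bundle $\mathcal E_b$. This group is a semidirect product of $\underline{G_b}$ and a connected normal subgroup \cite[section III.5]{FS}.

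Choose a decent representative for each of the finitely many classes $b$ with $X^b\neq\emptyset$. Then $b$ and $G_b$ are contained in $\bG(\mathbb Q_{p^s})$ for a suitable $s$, see \cite[chapter 1]{RZ}. So $\mathcal E_b$ and the action of $G_b$ on it are defined over $\mathbb F_{p^s}$. \emph{We assume from now on that $K$ contains $\mathbb Q_{p^s}$.} Over $X^b$, the isomorphisms between the modified bundle and $\mathcal E_b$ form a torsor. Its pushout to $\underline{G_b}$ is defined over $K$ and is $G$-equivariant. Twisting $\pi$ by it and extending by zero gives the sheaf $\cF_\pi$ of the introduction.

An object $\mathcal A\in\Dm(\mathrm{Bun}_{\bG,\overline{\mathbb F}_p})$ is \textbf{admissible} if the invariants $(i_b^*\mathcal A)^J$ are compact in $\Dm(\Spd\overline{\mathbb F}_p)$ for every $b$ and every open pro-$p$ subgroup $J\leq G_b$. Let $C$ be a completed algebraic closure of $K$, and fix a uniform open subgroup $G_0\leq G$.

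\begin{theorem}\label{general}
Let $\cF\in\Dm([X/\underline{G_0}])$, and let $\cV$ be a $\bG_K$-equivariant vector bundle on $X$.
\begin{enumerate}[(i)]
\item If $\cF$ is suave, then $\HH^j(X,\cF\otimes\cV)$ is an admissible locally analytic representation of $G_0$ for every $j$. Here $X$ may be any partial flag variety.
\item If the base change of $\cF$ to $C$ is the pullback along $\beta$ of an admissible object on $\Bun$, then $\cF$ is suave.
\end{enumerate}
\end{theorem}

If $\pi$ is admissible, then $i_{b!}\pi$ is admissible: its restriction to $\Bun^b$ has finite-dimensional invariants, and its restriction to any other stratum is zero. Its pullback along $\beta$ is the base change of $\cF_\pi$. Thus Theorem \ref{general} implies Theorem \ref{main}.

\section{Global sections}
\subsection{A criterion for admissibility}
In this subsection $G_0$ is any uniform pro-$p$ group.

\begin{theorem}\label{criterion}
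If $\Pi\in\D(BG_0^{\la})$ is suave, then $\HH^j(\Pi)$ is an admissible locally analytic representation for every $j$.
\end{theorem}

We make no assumption of boundedness or separatedness. As in \cite{Bode}, the proof passes to the Noetherian algebras $A_n$, proves finiteness over each of them, and then compares the levels. Fix a suave $\Pi$ and put
\[
N_n=A_n\otimes_\Lambda\Pi\in\D(A_n),\qquad \Pi^\diamond=[\Pi,K]^{\la}.
\]

\begin{lemma}\label{protensor}
\leavevmode
\begin{enumerate}[(i)]
\item The object $\Pi^\diamond$ is suave, and $\Pi^{\diamond\diamond}\cong\Pi$.
\item We have $\Pi^\diamond\cong\varinjlim_n[N_n,K]$ in $\D(\Lambda)$. For every $W\in\D(\Lambda)$, the natural map
\begin{equation}\label{star}
\Pi^\diamond\otimes W\to\varinjlim_n[N_n,W]
\end{equation}
is an isomorphism in $\D(\Lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem \ref{solidla}.(ii), the internal Hom of $\D(BG_0^{\la})$ is $[-,-]^{\la}$. Let $s$ be the structure map of $BG_0^{\la}$. By Theorem \ref{solidla}.(iii) we have $s^!=\omega\otimes s^*$ with $\omega$ invertible. Hence $\Pi^\diamond=\mathbb D\Pi\otimes\omega^{-1}$, and (i) follows from Lemma \ref{suave}. The same lemma shows that
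\[
\Pi^\diamond\otimes W\cong[\Pi,W]^{\la}
\]
whenever $W\in\D(K)$ carries the trivial action. For such $W$, adjunction gives
\[
[\Pi,W]^{\la}=\varinjlim_n\RG(G_0,[A_n\otimes\Pi,W])=\varinjlim_n[K\otimes_\Lambda(A_n\otimes\Pi),W].
\]
The map $\iota$ identifies $K\otimes_\Lambda(A_n\otimes\Pi)$ with $N_n$. It turns the residual action of $G_0$, by right translation on $A_n$, into the natural action on $N_n$. This proves the formula for $\Pi^\diamond$, and it proves that \eqref{star} is an isomorphism when the action on $W$ is trivial.

For general $W$, the map \eqref{star} is equivariant for the diagonal actions. Its underlying map in $\D(K)$ does not depend on the action on $W$. So it is an isomorphism.
\end{proof}

\begin{lemma}\label{levels}
For every $m$, the complex $N_m$ is perfect over $A_m$.
\end{lemma}
\begin{proof}
Consider the following two functors from $\D(A_m)$ to $\D(K)$:
\[
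F(W)=\iHom_{A_m}(N_m,W)=\iHom_\Lambda(\Pi,W),\qquad F'(W)=\varinjlim_{n\geq m}\iHom_\Lambda(N_n,W).
\]
By Theorem \ref{solidla}.(i), the functor $\RG(G_0,-)$ commutes with colimits and with tensoring by objects of $\D(K)$. Applying it to \eqref{star} gives
\[
F'(W)\cong\RG(G_0,\Pi^\diamond\otimes W).
\]
Hence $F'$ commutes with colimits, and $F'(W)\otimes E\to F'(W\otimes E)$ is an isomorphism for all $E\in\D(K)$.

There are transformations of $\D(K)$-enriched functors
\[
F(W)\to\iHom_\Lambda(N_m,W)\to F'(W)\to F(W).
\]
The first forgets $A_m$-linearity, the second is the map into the colimit, and the third restricts along the maps $\Pi\to N_n$. Their composite is the identity. So $F$ is a retract of $F'$ and inherits both properties.

It follows that $N_m^*\otimes_{A_m}W\to F(W)$ is an isomorphism for $W=A_m\otimes E$. Such objects generate $\D(A_m)$ under colimits, so $N_m$ is dualizable. Now apply Proposition \ref{perfect}.
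\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
By Lemma \ref{protensor}.(i), every suave object is of the form $\Pi^\diamond$ with $\Pi$ suave. So it is enough to show that $\HH^j(\Pi^\diamond)$ is admissible.

Put $M_n=\HH^{-j}(N_n)$. By Lemma \ref{levels}, this is a finitely generated Banach $A_n$-module. We have $N_n=A_n\otimes_{A_{n+1}}N_{n+1}$. Since $N_{n+1}$ is perfect, this tensor product can be computed over the underlying rings. Flatness of $A_{n+1}\to A_n$ then gives $A_n\otimes_{A_{n+1}}M_{n+1}\cong M_n$. Thus $M=\varprojlim M_n$ is coadmissible.

It remains to show that the natural $G_0$-equivariant map
\begin{equation}\label{compare}
\HH^j(\Pi^\diamond)=\varinjlim_n\HH^j([N_n,K])\to\varinjlim_nM_n^\vee
\end{equation}
is an isomorphism. By \eqref{star}, the functor $W\mapsto\varinjlim_n\Hom_{\D(K)}(N_n,W)$ commutes with filtered colimits. Fix $n$, write $N_n$ as a filtered colimit of compact objects of $\D(K)$, and consider the identity of $N_n$. We find $n'>n$ such that $N_{n'}\to N_n$ factors in $\D(K)$ through a compact object $Q$.

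Such a $Q$ is a finite sum of shifts of retracts of $\mathsf S$, so $\HH^j([Q,K])\to\HH^{-j}(Q)^\vee$ is an isomorphism. Both colimits in \eqref{compare} can be computed along these intermediate objects $Q$. Hence \eqref{compare} is an isomorphism, and $\HH^j(\Pi^\diamond)$ is the admissible representation dual to $M$.
\end{proof}

\subsection{Equivariant analytic $\mathcal D$-modules on flag varieties}
We return to a uniform open subgroup $G_0\leq G$ and an arbitrary partial flag variety $X$. Write $\bG^{\an}$ for the analytification of $\bG_K$, and $\bG^\dagger$ for the overconvergent neighbourhood of its identity. By Theorem \ref{derham},
\[
\bG^{\dR}=\bG^{\an}/\bG^\dagger,\qquad G_0^{\la}=\bG^{\an}\times_{\bG^{\dR}}G_0^{\sm}.
\]
The second equality says that locally analytic functions on $G_0$ are germs of analytic functions along $G_0\subseteq\bG^{\an}$. In particular, $G_0^{\la}$ acts on $X$ and is an extension of $G_0^{\sm}$ by $\bG^\dagger$. We obtain maps
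\[
BG_0^{\la}\xleftarrow{\ h\ }X/G_0^{\la}\xrightarrow{\ q\ }X^{\dR}/G_0^{\sm}=[X/\underline{G_0}]^{\dR}.
\]
All three stacks admit $!$-functors over $K$ \cite[section 6]{RC}. The homogeneity of $X$ enters through the next result.

\begin{proposition}\label{qsmooth}
The map $q$ is cohomologically smooth.
\end{proposition}
\begin{proof}
We use Lemma \ref{suave}.(iv) repeatedly. The base change of $q$ along the cover $X^{\dR}\to X^{\dR}/G_0^{\sm}$ is $X/\bG^\dagger\to X^{\dR}$, so it suffices to treat this map.

Let $\bG^\dagger$ act diagonally on $X\times\bG^{\an}$, by left translation on the second factor. The projection $(X\times\bG^{\an})/\bG^\dagger\to X/\bG^\dagger$ is a cohomologically smooth cover, since its base change to $X$ is $X\times\bG^{\an}\to X$. The substitution $(x,g)\mapsto(g^{-1}x,g)$ identifies its source with $X\times\bG^{\dR}$. We are reduced to the map
\[
X\times\bG^{\dR}\to X^{\dR},\qquad(y,g)\mapsto gy.
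\]
This factors as
\[
X\times\bG^{\dR}\xrightarrow{(y,g)\mapsto(y,gy)}X\times X^{\dR}\xrightarrow{\ \mathrm{pr}_2\ }X^{\dR}.
\]
The first arrow is a base change of $a^{\dR}$, where $a:X\times\bG^{\an}\to X\times X$ sends $(y,g)$ to $(y,gy)$. The map $a$ is smooth because $X$ is homogeneous, so Theorem \ref{derham}.(iii) applies. The second arrow is a base change of the structure map of the smooth variety $X$. Thus both arrows are cohomologically smooth.
\end{proof}

We can now prove the equivariant counterpart of Theorem \ref{bode}.

\begin{theorem}\label{sections}
Let $\cM\in\D(X^{\dR}/G_0^{\sm})$ be suave, and let $\cV$ be a $\bG_K$-equivariant vector bundle on $X$. Then $\HH^j(X,q^*\cM\otimes\cV)$ is an admissible locally analytic representation of $G_0$ for every $j$.
\end{theorem}
\begin{proof}
The bundle $\cV$ descends to a dualizable object on $X/G_0^{\la}$. So $q^*\cM\otimes\cV$ is suave, by Proposition \ref{qsmooth} and Lemma \ref{suave}. The base change of $h$ to the point is the structure map of $X$, so $h$ is cohomologically proper. Therefore $\Pi=h_*(q^*\cM\otimes\cV)$ is suave. By base change, the complex underlying $\Pi$ is $\RG(X,q^*\cM\otimes\cV)$. The result follows from Theorem \ref{criterion}.
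\end{proof}

\section{Realization}
\subsection{Passing to the quotient stack}
Write $\cX=[X/\underline{G_0}]$. Theorem \ref{aoki} concerns rigid varieties, so we first extend it to $\cX$.

\begin{proposition}\label{realize}
The functor $\rho$ on $X$ descends to a functor $\Dm(\cX)\to\D(\cX^{\dR})$, and this functor preserves suave objects.
\end{proposition}
\begin{proof}
Let $Y$ be a rigid variety and $Z\subseteq Y$ a compact subset with complement $j:U\to Y$. Both $\Dm(Z)$ and $\D(Z^{\dR})$ are obtained by dividing out the image of $j_!$. Since $\rho$ commutes with $j_!$, it induces a functor $\Dm(Z)\to\D(Z^{\dR})$. These functors commute with pullback along maps of pairs $(Y,Z)\to(Y',Z')$. They also commute with pushforward, which is computed by extension by zero to $Y$ followed by $!$-pushforward to $Y'$.

The arc-sheaf $\underline{G_0}$ is the closed subspace of $\bG^{\an}$ defined by the compact subset $G_0$. So for each $k\geq0$, the \v Cech nerve of $u:X^k\to\cX^k$ is the simplicial pair with terms
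\[
\bigl(X^k\times(\bG^{\an})^{km},\ X^k\times G_0^{km}\bigr),\qquad m\geq0.
\]
By descent we obtain symmetric monoidal functors $\rho:\Dm(\cX^k)\to\D((\cX^k)^{\dR})$. They commute with pullback along $u$, and along every map $f:\cX^k\to\cX^l$ composed of projections and diagonals. Any such $f$ is cohomologically proper in both formalisms, being a composite of representable proper maps and base changes of the structure map of $B\underline{G_0}$.

We claim that the canonical map $\rho f_*\to f_*\rho$ is an isomorphism. The analogous claim for $u$ can be checked after pullback along $u$. By base change it becomes the claim for $X^k\times G_0^k\to X^k$, which is a map of pairs. The composite $fu$ is a map of proper varieties $X^k\to X^l$ followed by $X^l\to\cX^l$, so the claim holds for $fu$. Hence it holds for $f$ on objects in the image of $u_*$. Finally, $u_*\one$ is the pullback of the smooth regular representation of $G_0^k$, and the Haar measure splits $\one\to u_*\one$. So every $\cF$ is a retract of $u_*u^*\cF$, and the claim follows.

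Suppose now that $\cF$ is suave. The maps \eqref{adjunction} and their triangle identities involve only tensor products, pullbacks and pushforwards along maps $f$ as above, together with the canonical base change and projection isomorphisms. All of these are preserved by $\rho$. Hence $\rho(\cF)$ is suave, with dual $\rho(\mathbb D\cF)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}.(i)]
By Proposition \ref{realize}, we can apply Theorem \ref{sections} to $\cM=\rho(\cF)$. The pullback of $q^*\cM$ to $X$ is $q_X^*\rho(\cF|_X)$. The descent datum restricts at each $g\in G_0$ to the isomorphism given by functoriality. So the representations obtained are those defined in subsection 3.1.
\end{proof}

\subsection{Sheaves on $\Bun$}
The geometric input is the motivic form of two theorems of Fargues--Scholze \cite[Theorems IV.1.19 and V.7.1]{FS}.

\begin{theorem}[{see \cite[Proposition 2.6, Theorem 3.1.(v)]{SchM}}]\label{bung}
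In the formalism $\Dm$ the following hold.
\begin{enumerate}[(i)]
\item The map $\beta_C:[X_C/\underline G]\to\mathrm{Bun}_{\bG,\overline{\mathbb F}_p}\times\Spd C$ is cohomologically smooth.
\item An object of $\Dm(\mathrm{Bun}_{\bG,\overline{\mathbb F}_p})$ is suave over $\Spd\overline{\mathbb F}_p$ if and only if it is admissible.
\end{enumerate}
\end{theorem}

We have stated (i) in the relative form which its proof gives. The fibre of $\beta_C$ over a family of bundles classifies those modifications of inverse type which are geometrically trivial, and it is thus open in a twisted form of a flag variety. Part (ii) is written in \cite{SchM} with coefficients in $\mathbb Z[1/p]$. As in \cite[section V.7]{FS}, the argument does not depend on the coefficient ring.

\begin{proof}[Proof of Theorem \ref{general}.(ii)]
Let $\cF_C$ be the pullback of the admissible object $\mathcal A$. By Theorem \ref{bung}.(ii) and base change, $\mathcal A_C$ is suave over $\Spd C$. The map $[X_C/\underline{G_0}]\to[X_C/\underline G]$ is cohomologically smooth, since its fibre is the discrete set $G/G_0$. By Theorem \ref{bung}.(i) and Lemma \ref{suave}.(iii), the object $\cF_C$ is therefore suave over $\Spd C$. As $\Spd C\to\Spd K$ is a cover, $\cF$ is suave by Lemma \ref{suave}.(ii).
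\end{proof}

Theorems \ref{general} and \ref{main} are now proved.

\section{Applications and examples}
\subsection{Cohomology without supports}
Let $X$ be the flag variety of a minuscule cocharacter.

\begin{corollary}\label{etalecor}
Let $e:Y\to X$ be a $G$-equivariant \'etale map of rigid varieties. Suppose that $e_!K$ has a finite equivariant filtration whose graded pieces are of the form $\cF_\pi$, for various $b$ and admissible $\pi$. Then $\HH^j(Y,e^*\cV)$ is a coadmissible $D(G,K)$-module for every $\bG_K$-equivariant vector bundle $\cV$ and every $j$.
\end{corollary}
\begin{proof}
The sheaf $e_!K$ is suave on $\cX$, by Theorem \ref{general}.(ii) and Lemma \ref{suave}.(ii). By Lemma \ref{classical} and Theorem \ref{general}.(i), the bounded complex
\[
\Pi=\RG_c\bigl(Y,e^*(\cV^\vee\otimes\Omega_X^d)\bigr)
\]
has admissible cohomology. As $Y$ has dualizing object $\Omega_Y^d[d]$, we have $\RG(Y,e^*\cV)\cong\mathrm{RHom}_K(\Pi[d],K)$.

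Write $\HH^i(\Pi)=\varinjlim M_n^\vee$, where $M=\varprojlim M_n$ is coadmissible. Each $M_n^\vee$ is a retract of $\mathsf S$ with dual $M_n$. So
\[
\mathrm{RHom}_K(\HH^i(\Pi),K)=\mathrm R\varprojlim M_n=M
\]
by \cite[section 3, Theorem B]{ST}. Hence $\HH^j(Y,e^*\cV)$ is the coadmissible module dual to $\HH^{d-j}(\Pi)$.
\end{proof}

If $Y=U$ is an open union of strata, then $e_!K$ is filtered by the sheaves attached to the trivial representations of the groups $G_b$ with $X^b\subseteq U$. This gives Corollary \ref{opencor}.

\subsection{Non-vanishing}
Each stratum, and each representation of $G_b$, does contribute to Theorem \ref{main}.

\begin{proposition}\label{nonzero}
Let $\mathcal L$ be the anticanonical bundle of $X$. If $X^b\neq\emptyset$ and $\pi\neq0$, then $\HH^j_c(X^b,\pi\otimes\mathcal L^k)\neq0$ for some $j$ and some $0\leq k\leq d$.
\end{proposition}
\begin{proof}
Suppose that all these groups vanish, and put $\mathcal E=q_X^*\rho(\cF_\pi)$. Since $\mathcal L$ is very ample, there is a finite map $\varphi:X\to\mathbb P^d$ with $\varphi^*\cO(1)=\mathcal L$. Then $\RG(\mathbb P^d,\varphi_*\mathcal E(k))=0$ for $0\leq k\leq d$. Beilinson's resolution of the diagonal gives $\varphi_*\mathcal E=0$, and so $\mathcal E=0$ because $\varphi$ is finite.

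Let $x\in X^b$, and let $K_x$ be the constant sheaf on the closed subset $\{x\}$. As $\rho$ is monoidal, $\RG(X,(\cF_\pi\otimes K_x)\otimes\cO_X)=0$. By Lemma \ref{classical}, the group in degree zero is the space of Galois invariants of $\pi\otimes_K\cO_{X,x}^{\mathrm{sh}}$. The Galois action is smooth and semilinear, so this space is nonzero by Galois descent. This is a contradiction.
\end{proof}

\subsection{Period maps}
Here $X$ is any partial flag variety. In the situation of Corollary \ref{periodcor}, the map $f$ descends to a map $S\to[X/\underline{G_0}]$, which we also call $f$. We view $\cM$ as a vector bundle on $S^{\dR}$ and put
\[
\HH^j(X,f^{\dR}_*\cM\otimes\cV):=\HH^j(X,q^*f^{\dR}_*\cM\otimes\cV).
\]

\begin{proof}[Proof of Corollary \ref{periodcor}]
The base change of $S\to[X/\underline{G_0}]$ to $X$ is $\widetilde S\to X$. This map is proper. It is also locally of quasi-finite dimension, since $\widetilde S$ is closed in $\widetilde S\times X$, which is pro-\'etale over $S\times X$. So $f^{\dR}$ is cohomologically proper by Theorem \ref{derham}.(iii). By base change we may replace $G_0$ by a uniform open subgroup, and $S$ by the corresponding finite \'etale cover.

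The stack $S^{\dR}$ is cohomologically smooth over $K$ and $\cM$ is dualizable, so $\cM$ is suave. Hence $f^{\dR}_*\cM$ is suave, and Theorem \ref{sections} applies.
\end{proof}

This proof uses neither motives nor $\Bun$. It applies in particular to the Hodge--Tate period map of a compact Shimura variety of Hodge type \cite{CS}. For differential complexes on Shimura varieties at infinite level, and their relation to completed cohomology, see \cite{Pan, Jiang}.

\subsection{Examples}
\subsubsection*{Example 1: The projective line}
For $\bG=\mathrm{GL}_2$ and $X=\mathbb P^1$, the non-basic stratum is $\mathbb P^1(\Qp)$, and $G_b$ is the diagonal torus. Germs of analytic functions along $\mathbb P^1(\Qp)$ are locally analytic functions. So for a character $\pi$ and a line bundle $\cV$, Theorem \ref{main} recovers the admissibility of locally analytic principal series with locally algebraic inducing character.

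\subsubsection*{Example 2: The open stratum}
For basic $b$ the stratum $X^b$ is open. The quotients of its $G_b$-torsor by compact open subgroups are $K$-forms of the local Shimura varieties for $\bG_b$, see \cite{SW}. For instance, let $F/\Qp$ be finite with uniformizer $\varpi$, and take $\bG=\mathrm{Res}_{F/\Qp}\mathrm{GL}_n$ and $X=\mathbb P^{n-1}$. Then $X^b$ is Drinfeld's space, and $G_b$ is the unit group of a division algebra. Modulo $\varpi^{\mathbb Z}$, Drinfeld's coverings correspond to finite-dimensional permutation representations of $G_b$, so Corollary \ref{etalecor} applies to them.

\subsubsection*{Example 3: Planes in five-space}
For $\bG=\mathrm{GL}_5$ and the Grassmannian of planes there are eight strata, indexed by the Newton polygons of $p$-divisible groups of height $5$ and dimension $2$. Consider the polygon with slopes $(\frac12,\frac12,\frac13,\frac13,\frac13)$. It is not basic. It meets the Hodge polygon only at the endpoints, so no Hodge--Newton decomposition reduces it to a Levi subgroup. Here $G_b=D_2^\times\times D_3^\times$, with central division algebras $D_2$ and $D_3$ of degrees $2$ and $3$ over $\Qp$. Theorem \ref{main} and Proposition \ref{nonzero} attach nonzero admissible locally analytic representations of $\mathrm{GL}_5(\Qp)$ to every pair of nonzero finite-dimensional smooth representations of $D_2^\times$ and $D_3^\times$.

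\begin{thebibliography}{99}
\bibitem{And} G.~Andreychev, \emph{Pseudocoherent and perfect complexes and vector bundles on analytic adic spaces}, arXiv:2105.12591.
\bibitem{ABLRS} J.~Ansch\"utz, G.~Bosco, A.-C.~Le Bras, J.~E.~Rodr\'iguez Camargo, P.~Scholze, \emph{Analytic de Rham stacks of Fargues--Fontaine curves}, arXiv:2510.15196.
\bibitem{Aoki} K.~Aoki, \emph{Berkovich $2$-motives and normed ring stacks}, arXiv:2603.01877.
\bibitem{Ard} K.~Ardakov, \emph{Equivariant $\mathcal D$-modules on rigid analytic spaces}, Ast\'erisque 423 (2021).
\bibitem{AW} K.~Ardakov, S.~Wadsley, \emph{Global sections of equivariant line bundles on the $p$-adic upper half plane}, preprint, 2023.
\bibitem{Ber} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).
\bibitem{Bode} A.~Bode, \emph{A Proper Mapping Theorem for coadmissible D-cap-modules}, arXiv:1807.01086.
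\bibitem{CS} A.~Caraiani, P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem{CFS} M.~Chen, L.~Fargues, X.~Shen, \emph{On the structure of some $p$-adic period domains}, Camb. J. Math. 9 (2021).
\bibitem{DLB} G.~Dospinescu, A.-C.~Le Bras, \emph{Rev\^etements du demi-plan de Drinfeld et correspondance de Langlands $p$-adique}, Ann. of Math. 186 (2017).
\bibitem{FS} L.~Fargues, P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem{HaM} D.~Hansen, L.~Mann, \emph{$p$-adic sheaves on classifying stacks, and the $p$-adic Jacquet--Langlands correspondence}, arXiv:2207.04073.
\bibitem{HM} C.~Heyer, L.~Mann, \emph{$6$-functor formalisms and smooth representations}, arXiv:2410.13038.
\bibitem{Jiang} Y.~Jiang, \emph{Differential operators on locally analytic Shimura varieties}, arXiv:2604.09116.
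\bibitem{KS} M.~Kashiwara, W.~Schmid, \emph{Quasi-equivariant $\mathcal D$-modules, equivariant derived category, and representations of reductive Lie groups}, in: Lie Theory and Geometry, Progr. Math. 123, Birkh\"auser, 1994.
\bibitem{LSW1} Z.~Li, B.~Su, Z.~Wu, \emph{Locally analytic vectors in the completed cohomology of quaternionic Shimura curves}, arXiv:2601.13625.
\bibitem{LSW2} Z.~Li, B.~Su, Z.~Wu, \emph{Bernstein--Zelevinsky duality for equivariant vector bundles on Drinfeld spaces}, arXiv:2611.23831.
\bibitem{Mann} L.~Mann, \emph{A $p$-adic $6$-functor formalism in rigid-analytic geometry}, arXiv:2206.02022.
\bibitem{Or} S.~Orlik, \emph{Equivariant vector bundles on Drinfeld's upper half space}, Invent. Math. 172 (2008).
\bibitem{OS} S.~Orlik, M.~Strauch, \emph{On Jordan--H\"older series of some locally analytic representations}, J. Amer. Math. Soc. 28 (2015).
\bibitem{Pan} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves II}, arXiv:2209.06366.
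\bibitem{PSS} D.~Patel, T.~Schmidt, M.~Strauch, \emph{Locally analytic representations of $\mathrm{GL}(2,L)$ via semistable models of $\mathbb P^1$}, J. Inst. Math. Jussieu 18 (2019).
\bibitem{RZ} M.~Rapoport, Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, 1996.
\bibitem{RR1} J.~Rodrigues Jacinto, J.~E.~Rodr\'iguez Camargo, \emph{Solid locally analytic representations of $p$-adic Lie groups}, Represent. Theory 26 (2022).
\bibitem{RR2} J.~Rodrigues Jacinto, J.~E.~Rodr\'iguez Camargo, \emph{Solid locally analytic representations}, arXiv:2305.03162.
\bibitem{RC} J.~E.~Rodr\'iguez Camargo, \emph{The analytic de Rham stack in rigid geometry}, arXiv:2401.07738.
\bibitem{STb} P.~Schneider, J.~Teitelbaum, \emph{$p$-adic boundary values}, Ast\'erisque 278 (2002).
\bibitem{ST} P.~Schneider, J.~Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).
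\bibitem{SchB} P.~Scholze, \emph{Berkovich motives}, arXiv:2412.03382.
\bibitem{SchM} P.~Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.
\bibitem{SchR} P.~Scholze, \emph{Geometrization of the real local Langlands correspondence}, lecture notes, 2024.
\bibitem{SW} P.~Scholze, J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207, 2020.
\end{thebibliography}
\end{document}
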